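# Lagrangian spheres in Milnor fibers that are not vanishing cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We answer negatively, in every complex dimension $n\ge 2$, the question whether each Lagrangian sphere in the Milnor fiber of an isolated hypersurface singularity is a vanishing cycle. For every isolated singularity $x^2+g(y_1,\dots,y_n)$ with $g$ of multiplicity at least $6$, the Lagrangian spheres fall into infinitely many monodromy orbits, and the symplectic monodromy group has infinite index in the group generated by Dehn twists. For $n$ even, infinitely many orbits occur among the spheres that are smoothly isotopic to a single vanishing cycle. For $x^2+\sum y_i^{2d}$ with $d\ge3$ odd, there is a Lagrangian sphere that no homeomorphism takes to a vanishing cycle. The spheres come from a degeneration to a hypersurface fibered in quadrics over a hyperelliptic curve.

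MSC 2020: 53D12; 32S55, 53D40.

## 0. Introduction and outline.

The Milnor fiber $M_f$ of an isolated singularity $f:(\mathbb C^{n+1},0)\to(\mathbb C,0)$ is an exact symplectic manifold, and its vanishing cycles are Lagrangian spheres ([Ar], [Se3]). Donaldson [Do] asked whether every Lagrangian sphere in a complex algebraic variety arises from a nodal degeneration. For Milnor fibers the question takes the following form.

> **Q.** *Let $n\ge2$. Is every Lagrangian sphere in $M_f$ Hamiltonian isotopic to a vanishing cycle of $f$?*

The answer is yes for the surface singularities of type $A$ ([Hi], [Wu]). More complicated Milnor fibers contain exact tori ([Ke2]) and carry symplectomorphisms not generated by Dehn twists ([H-K]). In high dimensions, reparametrizing a vanishing cycle can also produce a Dehn twist outside the monodromy group ([DR-E]; see [K-S-W] for a recent account). These results do not produce new embedded spheres. In the projective case, Greer [Gr] found a counterexample to Donaldson's question in a rigid Calabi–Yau threefold. Rigidity is not available for Milnor fibers, whose middle homology is spanned by vanishing cycles.

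In this work we show that the answer to Q is no, in two ways:

1. Infinitely many counterexamples exist for each double point $x^2+g(y)$ with $g$ of multiplicity at least $6$. For $n$ even they can be taken smoothly isotopic to a vanishing cycle (Theorem 4.1.2).
2. For certain Brieskorn singularities, such as $x^2+y^6+z^6$, one counterexample is not a vanishing cycle even up to homeomorphism (Theorem 4.2.1).

The route to (1) is summarized by:

$$\boxed{\text{the monodromy commutes with }\iota:x\mapsto -x}$$
$$\Downarrow$$
$$\boxed{\dim HF(L,\iota L)\text{ is constant on monodromy orbits}}$$
$$\Downarrow$$
$$\boxed{\text{spheres on which it is unbounded, found by degeneration, give infinitely many orbits}}$$

The obstruction has a classical one-dimensional ancestor: the monodromy of hyperelliptic curves commutes with the hyperelliptic involution ([B-H]). Our spheres are matching spheres of the kind used in [Kh-S] over the plane and in [Sm] over curves of higher genus.

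*Convention.* Standard terminology for Liouville domains, Floer theory, and singularities follows [C-E], [Se3], and [A-G-V] respectively.

- Throughout, $n\ge2$. A Lagrangian $n$-sphere is thus exact, and any Lagrangian isotopy of it is Hamiltonian.
- Points of $\mathbb C^{n+1}$ are written $(x,y)$ with $y\in\mathbb C^n$. We set $\iota(x,y)=(-x,y)$ and $q(y)=\sum y_i^2$. A function is *even* if it is $\iota$-invariant.
- Floer cohomology is taken over $\mathbb F_2$, and $hf:=\dim HF$.

**Outline.**

1. Milnor fibers of double points and their involution.
2. The model hypersurface and its Lagrangian spheres.
3. Degeneration of Milnor fibers to the model.
4. Lagrangian spheres that are not vanishing cycles.

## 1. Milnor fibers of double points and their involution.

### 1.1 Liouville domains with an involution.

**Definition 1.1.1 [$\iota$-domain].** An *$\iota$-domain* is a Liouville domain $(W,\lambda)$ with an involution $\iota$ that preserves $\lambda$. Its completion is denoted by $\widehat W$. A *homotopy* is a smooth one-parameter family of $\iota$-domains. We write $W\prec W'$ if there is an equivariant codimension-$0$ embedding $e:W\to\widehat{W'}$ such that $e^*\lambda'-c\lambda$ is exact for some constant $c>0$.

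The Liouville flow is equivariant and moves any compact subset of $\widehat{W'}$ into $W'$. Hence $\prec$ is transitive.

Our examples are of the following form. An *ellipsoid* is a set $E=\{\rho\le1\}\subset\mathbb C^{n+1}$, where $\rho$ is an even positive-definite Hermitian form. Let $h$ be even and holomorphic near $E$. Call $(h,E)$ *regular* if $0$ is a regular value of $h$ on $E$ and $\{h=0\}$ is transverse to $\partial E$. In that case
$$Z(h,E):=\big(\{h=0\}\cap E,\ -d^c\rho\big)$$
is an $\iota$-domain. Regularity is open under $C^1$-small changes of $h$.

**Lemma 1.1.2 [transport].** *A homotopy $W_t$ gives a smooth family of equivariant exact symplectomorphisms $\widehat W_0\to\widehat W_t$, starting at the identity. In particular, $W_0\prec W_1\prec W_0$.*

*Proof.* Without the involution this is [C-E: Proposition 11.8], proved by Gray stability and Moser's method. Trivialize the family by an averaged lift of $\partial_t$, and take invariant cutoff functions in that proof. The vector fields to be integrated are then determined by invariant data, and so are invariant. □

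**Lemma 1.1.3 [nested ellipsoids].** *If $(h,E)$ and $(h,E')$ are regular and $E\subset\operatorname{Int}E'$, then $Z(h,E)\prec Z(h,E')$. The embedding can be taken smoothly isotopic to the inclusion.*

*Proof.* Let $\rho,\rho'$ define $E,E'$, and choose $c<1$ with $E\subset\{\rho'<c\}$. For $C$ large, a regularized maximum $\varphi$ of $\rho$ and $C(\rho'-c)$ is even and strictly plurisubharmonic. It equals $\rho$ near $E$ and $C(\rho'-c)$ near $\partial E'$.

Thus $Z(h,E)$ is a Liouville subdomain of $(\{h=0\}\cap E',-d^c\varphi)$. The functions $(1-t)\varphi+t\rho'$ give a homotopy from the latter to $Z(h,E')$. Apply Lemma 1.1.2. □

### 1.2 Monodromy and vanishing cycles.

Let $f=x^2+g(y)$ have an isolated critical point at $0$, and let $\mathbb B$ be a Milnor ball for $f$. If $h$ is even, holomorphic, and sufficiently $C^1$-close to $f$ on $\mathbb B$, then $\{h=0\}$ is transverse to $\partial\mathbb B$ and $h$ has finitely many critical points in $\mathbb B$.

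Any two such functions $h_0,h_1$ with $0$ a regular value are joined by a path of such functions. Indeed, in the complex family $h_0+s(h_1-h_0)+t$ the singular members form a proper analytic subset. The *Milnor fiber*
$$M_f:=Z(h,\mathbb B)$$
is therefore well defined up to homotopy of $\iota$-domains.

The Jacobian rings of $f$ and $g$ agree, so $f$ has a miniversal unfolding of the form $h_s=x^2+g_s(y)$, $s\in S$. Let $\Delta\subset S$ be the discriminant. Transport along loops in $S-\Delta$ acts on the isotopy classes of Lagrangian spheres in $\widehat M_f$. This is the action of the *symplectic monodromy group*
$$\Gamma_f\subset\pi_0\mathrm{Symp}_c(\widehat M_f),$$
which is generated by the Dehn twists along vanishing cycles.

The latter are defined as follows. Suppose that $\{h_s=0\}$ has a single node. For small $t\neq0$, the Lefschetz thimble of $h_s$ at the node meets $\{h_s=t\}$ in a small Lagrangian sphere. A sphere in $\widehat M_f$ is a *vanishing cycle* if it is Hamiltonian isotopic to the transport of such a small sphere along a path in $S-\Delta$.

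**Lemma 1.2.1 [symmetry of vanishing cycles].** *Every vanishing cycle of $x^2+g(y)$ is Hamiltonian isotopic to an $\iota$-invariant sphere. Each element of $\Gamma_f$ acts on isotopy classes of Lagrangian spheres as an $\iota$-equivariant symplectomorphism does.*

*Proof.* The node lies on $\{x=0\}$. Since $\iota$ fixes it and preserves both $h_s$ and the Kähler form, $\iota$ preserves the thimble. Transport is equivariant by Lemma 1.1.2. □

### 1.3 The asymmetry of a Lagrangian sphere.

We use the following known facts about Lagrangian spheres $A,K,K'$ in a Liouville domain $W$ or its completion.

- **(F1)** $hf(K,K')$ is symmetric. It is invariant under Hamiltonian isotopy of either sphere and under applying a symplectomorphism to both. Also $hf(K,K)=2$ and $hf(K,K')\ge|[K]\cdot[K']|$. ([Se3].)
- **(F2)** $hf(K,K')$ is unchanged by an exact codimension-$0$ embedding of $W$ into another Liouville manifold. ([Se3: Lemma 7.5], [A-S: Lemma 7.2].)
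- **(F3)** $HF(K,K')$ is a direct sum over the components of the space of paths in $W$ from $K$ to $K'$. Suppose that $K\cap K'$ is clean. If a union of these path components contains, as constant paths, exactly one component $C$ of $K\cap K'$, then its summand is $H^*(C;\mathbb F_2)$. ([Po], [Se1: Sec. 3].)
- **(F4)** For the Dehn twist $\tau_A$ and every $m\ge1$,
$$hf(A,K)\,hf(A,K')-hf(K,K')\ \le\ hf(\tau_A^mK,K')\ \le\ hf(K,K')+m\,hf(A,K)\,hf(A,K').$$
The lower bound is Keating's inequality [Ke1: Proposition 7.4]. The upper bound follows by applying Seidel's exact sequence [Se2] $m$ times.

**Definition/Lemma 1.3.1 [asymmetry].** The *asymmetry* of a Lagrangian sphere $L$ in an $\iota$-domain or its completion is
$$a(L):=hf(L,\iota L).$$
*It is preserved by the embeddings of Definition 1.1.1. In $\widehat M_f$ it is constant on $\Gamma_f$-orbits, and it equals $2$ on vanishing cycles.*

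*Proof.* The first statement follows from (F2) and equivariance. The second follows from (F1) and Lemma 1.2.1. □

## 2. The model hypersurface and its Lagrangian spheres.

### 2.1 Spheres from arcs on a hyperelliptic curve.

For $d\ge3$ odd, let
$$V_d:=\{x^2+q(y)^d=1\}\subset\mathbb C^{n+1},\qquad \Sigma_d:=\{x^2+w^d=1\}\subset\mathbb C^2 .$$
Both are smooth. The curve $\Sigma_d$ is a double cover of the $w$-plane, branched at the $d$-th roots of unity. Denote its covering involution by $\iota$ as well. The map
$$\pi:V_d\to\Sigma_d,\qquad (x,y)\mapsto (x,q(y))$$
is equivariant. Its fibers are affine quadrics, singular exactly over $b_\pm:=(\pm1,0)$.

Choose a ball $\mathbb B_R$ transverse to $V_d$, with $R^2>5+4^d$. The *model* is the $\iota$-domain $W_d:=V_d\cap\mathbb B_R$.

**Definition 2.1.1 [matching sphere].** A *matching arc* is a smoothly embedded arc $\gamma\subset\Sigma_d\cap\{|w|\le4\}$ from $b_+$ to $b_-$ that is a straight ray in the coordinate $w$ near each end. Its *matching sphere* is
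$$L_\gamma:=\{(x,\sqrt w\,u)\ :\ (x,w)\in\gamma,\ u\in S^{n-1}\subset\mathbb R^n\}\subset W_d .$$

**Lemma 2.1.2 [basic properties].** (Cf. [Kh-S: Sec. 6].) *$L_\gamma$ is an embedded Lagrangian sphere, and $\iota L_\gamma=L_{\iota\gamma}$. Isotopic matching arcs give Hamiltonian isotopic spheres. If $\gamma,\delta$ cross transversely and leave $b_\pm$ along different rays, then $L_\gamma\cap L_\delta$ is clean. It consists of one $S^{n-1}$ over each crossing and one point over each of $b_\pm$.*

*Proof.* Over the interior of $\gamma$, the set $L_\gamma$ is an $S^{n-1}$-bundle. Write $\sigma=\sqrt w$ along $\gamma$. The tangent space is spanned by $(\dot x,\dot\sigma u)$ and the vectors $(0,\sigma\xi)$ with $\xi\in\mathbb R^n$, $\xi\perp u$. The standard symplectic form vanishes on each pair of these.

Near $(\pm1,0)\in V_d$, $y$ is a local coordinate and $L_\gamma$ is a plane $e^{i\theta}\mathbb R^n$. Hence $L_\gamma$ is a smooth sphere, and different rays give transverse planes. Over a transverse crossing, a vector tangent to both spheres projects to zero in $\Sigma_d$. It is therefore tangent to their common $S^{n-1}$. The remaining statements are immediate. □

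### 2.2 Spiral arcs and their asymmetry.

In this subsection $d=3$, so $\Sigma:=\Sigma_3$ is a once-punctured torus.

**A pair of pants in $\Sigma$.**

Let $\gamma_0$ be the preimage of the segment $[0,1]$ of the $w$-plane. It is an $\iota$-invariant matching arc through the ramification point $(0,1)$.

The circle $|w+\frac12|=1$ encloses $0$ and the two non-real cube roots of unity, but not $1$. Its preimage thus consists of two disjoint circles $c$ and $c'=\iota c$. Each meets $\gamma_0$ once and transversely. Name them so that $\gamma_0$, starting from $b_+$, meets $c$ first. Let $\alpha,\alpha'\in\pi_1(\Sigma,b_+)$ be the classes of $c,c'$, joined to $b_+$ along $\gamma_0$.

**Lemma 2.2.1 [freeness].** *The classes $\alpha,\alpha'$ freely generate a free subgroup of $\pi_1(\Sigma,b_+)$.*

*Proof.* Let $P$ be the preimage of $\{|w+\frac12|\ge1\}$. It is a pair of pants with boundary $c\cup c'$ and one puncture, and it deformation retracts to $c\cup(\gamma_0\cap P)\cup c'$. So $\pi_1(P)$ is free on the two loops. The rest of $\Sigma$ is a double cover of a disc with two branch points, hence an annulus. Attaching this annulus is an HNN extension, into which $\pi_1(P)$ injects. □

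**The spheres $L_k$.**

Choose a thin collar $N=[-1,1]\times\mathbb R/\mathbb Z$ of $c$, disjoint from $\iota N$ and from $b_\pm$. Arrange that $\gamma_0$ traverses $N$ along $[-1,1]\times\{0\}$ in the increasing direction. Let $\chi:[-1,1]\to[0,1]$ be smooth, equal to $0$ near $-1$ and to $1$ near $1$, with $\chi'>0$ wherever $0<\chi<1$.

For $k\ge0$, define $\gamma_k$ by replacing $\gamma_0\cap N$ with the spiral
$$s\longmapsto(s,\,k\chi(s)).$$
This is a matching arc. Set $L_k:=L_{\gamma_k}\subset W_3$. Note that $\iota L_0=L_0$.

**Proposition 2.2.2 [unbounded asymmetry].** *For $k\ge1$, both $a(L_k)$ and $hf(L_k,L_0)$ are at least $2k-2$.*

*Proof.* Let $\delta$ be $\iota\gamma_k$, oriented from $b_+$ to $b_-$. It agrees with $\gamma_0$ outside $\iota N$ and spirals in $\iota N$.

A path in $W_3$ from $L_k$ to $L_\delta$ projects under $\pi$ to a path from $\gamma_k$ to $\delta$. Closing it up along these two arcs gives a loop at $b_+$. Call its class in $\pi_1(\Sigma,b_+)$ the *label* of the path. The label is constant on each component of the path space.

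With $c$ suitably oriented, the points of $\gamma_k\cap\delta$ have the following labels.

| Position | Label |
|---|---|
| common segment before the spiral in $N$ | $1$ |
| transverse crossing in $N$ at $k\chi(s)=j$, $0<j<k$ | $\alpha^j$ |
| common segment between the two spirals | $\alpha^k$ |
| all later intersection points | $\alpha^k(\alpha')^{i}$ for some $i\in\mathbb Z$ |

By Lemma 2.2.1, each label $\alpha^j$ with $0<j<k$ occurs at exactly one point.

Perturb $\delta$ slightly near the common segments, so that the hypotheses of Lemma 2.1.2 hold. A new intersection point near a common segment has the label of that segment. So the intersection of the two spheres is now clean, and for $0<j<k$ the label $\alpha^j$ is carried by exactly one component, a copy of $S^{n-1}$. By (F3), each of these $k-1$ labels contributes $2$ to $hf(L_k,\iota L_k)$.

The same argument with $\delta=\gamma_0$ bounds $hf(L_k,L_0)$. □

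## 3. Degeneration of Milnor fibers to the model.

The polynomial $x^2+q^d$ has a non-isolated singularity. We show that the compact piece $W_d$ of its level set nevertheless embeds in the Milnor fibers of isolated singularities. The fundamental group used in Sec. 2.2 dies under these embeddings, but the asymmetry survives by Definition/Lemma 1.3.1.

### 3.1 The homogeneous case.

Call a form $H(y)$ of degree $2d$ *nondegenerate* if $0$ is its only critical point. Let $H_0:=\sum y_i^{2d}$. For any form $H$ of degree $2d$, the sum $H+\varepsilon H_0$ is nondegenerate for all but finitely many $\varepsilon$.

**Lemma 3.1.1 [homogeneous Milnor fibers].** *For $d\ge3$ odd, the $\iota$-domains $M_{x^2+H}$ with $H$ nondegenerate of degree $2d$ are all homotopic, and $W_d\prec M_{x^2+H}$.*

*Proof.* The weighted Euler vector field is tangent to $\{x^2+H=0\}$ and transverse to all round spheres about $0$. Thus the unit ball $\mathbb B_1$ is a Milnor ball, and $M_{x^2+H}=Z(x^2+H-t,\mathbb B_1)$ for small $t>0$. The nondegenerate forms make up a connected set, and one value of $t$ works along any compact path of them. This gives the first statement.

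Now take $H=q^d+\varepsilon H_0$ nondegenerate, with $\varepsilon>0$ small. Then $W_d$ is homotopic to $Z(x^2+H-1,\mathbb B_R)$. The scaling
$$(x,y)\mapsto(t^{1/2}x,\ t^{1/2d}y)$$
identifies the latter with $Z(x^2+H-t,E_t)$, where $E_t$ is the image of $\mathbb B_R$. For small $t$, $E_t\subset\operatorname{Int}\mathbb B_1$. Apply Lemma 1.1.3. □

### 3.2 General double points.

**Definition 3.2.1 [admissible singularity].** An isolated singularity $f=x^2+g(y_1,\dots,y_n)$ is *admissible* if either

- (a) $g$ has multiplicity at least $6$, or
- (b) $n=2$ and $g=y_1^a+y_2^b$ with $\frac1a+\frac1b<\frac13$.

**Proposition 3.2.2 [embedding of the model].** *If $f$ is admissible, then $W_3\prec M_f$.*

*Proof.* (a) Let $g_6$ be the degree-$6$ part of $g$, possibly zero. Fix a small $\eta>0$ such that $H:=g_6+\eta\sum y_i^6$ is nondegenerate, and then a small $t>0$ as in Lemma 3.1.1. Consider
$$h_r:=f+\eta\sum y_i^6-t\,r^6 .$$
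The function $f+\eta\sum y_i^6$ has finitely many critical values on the Milnor ball $\mathbb B$ of $f$. So $Z(h_r,\mathbb B)$ represents $M_f$ for all small $r>0$.

Let $E_r$ be the image of $\mathbb B_1$ under $(x,y)\mapsto(r^3x,ry)$. On $\mathbb B_1$,
$$r^{-6}h_r(r^3x,ry)=x^2+H(y)-t+O(r)$$
in the $C^1$-norm. Hence $Z(h_r,E_r)$ is homotopic to $M_{x^2+H}$ for small $r$. Lemma 1.1.3 and Lemma 3.1.1 now give $W_3\prec M_{x^2+H}\prec M_f$.

(b) After a unitary change of the coordinates of the model, we may take $q=2y_1y_2$. The hypothesis provides weights $\nu_1>6/a$ and $\nu_2>6/b$ with $\nu_1+\nu_2=2$. Fix a small $\eta>0$ and set $h_r:=f+\eta(q^3-r^6)$. As before, $Z(h_r,\mathbb B)$ represents $M_f$ for small $r>0$. As $r\to0$,
$$\eta^{-1}r^{-6}\,h_r\big(\eta^{1/2}r^3x,\ r^{\nu_1}y_1,\ r^{\nu_2}y_2\big)\ \longrightarrow\ x^2+q^3-1$$
in the $C^1$-norm on $\mathbb B_R$. Apply Lemma 1.1.3 to the image of $\mathbb B_R$ under this scaling. □

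## 4. Lagrangian spheres that are not vanishing cycles.

### 4.1 Infinitely many monodromy orbits.

The following lemma transfers asymmetry from one sphere to another through a Dehn twist.

**Lemma 4.1.1 [twisting a symmetric sphere].** *Let $A,K$ be Lagrangian spheres in $\widehat M_f$ with $\iota K=K$, $hf(A,K)\ne0$, and $a(A)\ge9$. Then*
$$a(\tau_A^8K)\ \ge\ a(A)-11 .$$

*Proof.* Put $A':=\iota A$, $K_1:=\tau_A^8K$, and $p:=hf(A,K)=hf(A',K)\ge1$. The map $\iota\tau_A\iota$ is a Dehn twist $\tau_{A'}$ along $A'$, so $\iota K_1=\tau_{A'}^8K$. The two bounds in (F4) for $\tau_A$ give
$$hf(K_1,A')\ge p\,a(A)-p,\qquad hf(K_1,K)\le2+8p^2 .$$
The lower bound in (F4) for $\tau_{A'}$ then gives
$$a(K_1)=hf(\tau_{A'}^8K,K_1)\ \ge\ p\cdot hf(A',K_1)-hf(K,K_1)\ \ge\ p^2\big(a(A)-9\big)-2 .$$
Since $p\ge1$ and $a(A)\ge9$, the lemma follows. □

The exponent $8$ is chosen because of the following fact.

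- **(F5)** For $n$ even, the eighth power of a Dehn twist along a Lagrangian $n$-sphere is smoothly isotopic to the identity, with compact support. (See [K-RW] and the references there; for $n=2$ the square suffices, [Se1].)

**Theorem 4.1.2 [spheres beyond the monodromy].** *Let $n\ge2$, and let $f=x^2+g(y_1,\dots,y_n)$ be admissible.*

1. *The Hamiltonian isotopy classes of Lagrangian spheres in $\widehat M_f$ that are not vanishing cycles form infinitely many $\Gamma_f$-orbits.*
2. *$\Gamma_f$ has infinite index in the subgroup of $\pi_0\mathrm{Symp}_c(\widehat M_f)$ generated by Dehn twists.*
3. *If $n$ is even, there are a vanishing cycle $v$ and Lagrangian spheres $K_1,K_2,\dots$, all smoothly isotopic to $v$, that lie in pairwise distinct $\Gamma_f$-orbits and are not vanishing cycles.*

*Proof.* By Proposition 3.2.2, we may regard the spheres $L_k$ as lying in $\widehat M_f$. By Proposition 2.2.2 and (F2), we have there
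$$a(L_k)\ge2k-2,\qquad hf(L_k,L_0)\ge2k-2,\qquad \iota L_0=L_0 .$$

(1) The asymmetry is constant on orbits, equals $2$ on vanishing cycles, and is unbounded on the $L_k$.

(2) The function $\phi\mapsto a(\phi L_0)$ is constant on each coset $\Gamma_f\phi$. By Lemma 4.1.1, its value at $\tau_{L_k}^8$ is at least $2k-13$ for $k\ge6$. So there are infinitely many cosets.

(3) Choose vanishing cycles $v_1,\dots,v_\mu$ that form a basis of $H_n(M_f;\mathbb Z)$. By Lemma 1.2.1 we may take them to be $\iota$-invariant. Since $n$ is even, $[L_k]\cdot[L_k]=\pm2$, so $[L_k]\cdot[v_i]\neq0$ for some $i$. One of the $v_i$, call it $v$, has this property for infinitely many $k$.

For those $k$, $hf(L_k,v)\ne0$ by (F1). Lemma 4.1.1 gives $a(\tau_{L_k}^8v)\ge2k-13$ when also $k\ge6$. Each sphere $\tau_{L_k}^8v$ is smoothly isotopic to $v$ by (F5). Pass to a subsequence on which the asymmetry exceeds $2$ and is strictly increasing. □

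### 4.2 A sphere that is not a vanishing cycle up to homeomorphism.

The spheres in Theorem 4.1.2 (3) are images of vanishing cycles under symplectomorphisms outside $\Gamma_f$. One may therefore weaken Q by allowing arbitrary symplectomorphisms in place of Hamiltonian isotopies. The answer remains no.

**Theorem 4.2.1 [a sphere with even intersection numbers].** *Let $n\ge2$, let $d\ge3$ be odd, and let $f=x^2+\sum_{i=1}^ny_i^{2d}$. There is a Lagrangian sphere $A\subset\widehat M_f$ whose intersection number with every class in $H_n(M_f;\mathbb Z)$ is even. No homeomorphism of $\widehat M_f$ takes $A$ to a vanishing cycle.*

*Proof.* Consider the path in the $w$-plane that runs along the real axis from $0$ to $-2$, then once around the circle $|w|=2$, and then back to $0$. Lift it to $\Sigma_d$, starting at $b_+$.

Since $d$ is odd, $1-w^d>0$ on the negative real axis, and $x$ changes sign around the circle. The lift is thus an embedded arc from $b_+$ to $b_-$. Round its corners, and let $A\subset W_d$ be its matching sphere. Up to the rounding, $A$ is the union of the following pieces:

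- the two lifts of the disc $\{y\in i\mathbb R^n:|y|\le\sqrt2\}$;
- a lift of the tube $(\theta,u)\mapsto i\sqrt2\,e^{i\theta}u$, with $0\le\theta\le\pi$ and $u\in S^{n-1}$.

By Lemma 3.1.1, we may compute intersection numbers in $M_{x^2+H}$ with $H=q^d+\varepsilon H_0$ and $\varepsilon>0$ small. After rescaling, this Milnor fiber is a compact domain in
$$X:=\{x^2+H(y)=1\}.$$
The image of $A$ is smoothly isotopic to the cycle $A_\varepsilon\subset X$ obtained by lifting the same discs and tube through the double cover $\mathrm{pr}:X\to\mathbb C^n$.

For real $r\ge0$ and $u\in S^{n-1}$,
$$H(ire^{i\theta}u)=-r^{2d}e^{2di\theta}\big(1+\varepsilon H_0(u)\big).$$
Hence $H\ne1$ on $i\mathbb R^n$, and $H\neq 1$ on the extended tube
$$(r,\theta,u)\mapsto ire^{i\theta}u,\qquad r\ge\sqrt2,\quad 0\le\theta\le\pi .$$
The extended tube therefore lifts to a locally finite $(n+1)$-chain in $X$. Its sides $\theta=0$ and $\theta=\pi$ lie on opposite sheets over $i\mathbb R^n$. Its boundary mod $2$ is thus $A_\varepsilon+\mathrm{pr}^{-1}(i\mathbb R^n)$.

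The map $\mathrm{pr}$ is unramified over $i\mathbb R^n$. So for every compact $n$-cycle $z$ in $X$,
$$z\cdot A_\varepsilon\ \equiv\ z\cdot\mathrm{pr}^{-1}(i\mathbb R^n)\ \equiv\ \mathrm{pr}_*z\cdot i\mathbb R^n\ =\ 0\pmod 2,$$
because $H_n(\mathbb C^n)=0$. This proves the first statement.

Since $f$ is not of type $A_1$, it deforms to $A_2$, and so two of its vanishing cycles have intersection number $\pm1$. The monodromy acts transitively on the homology classes of vanishing cycles, up to sign ([A-G-V: Sec. 3]). Every vanishing cycle therefore has odd intersection number with some class. This property is preserved by homeomorphisms, and it fails for $A$. □

*Comparison 4.2.2 [K3 surfaces of degree 2].* For $n=2$ and $d=3$, the degeneration of a sextic to a triple conic is the one that underlies the unigonal divisor in Shah's moduli space [Sh]. That divisor corresponds to $(-2)$-classes of divisibility $2$, and the sphere of Theorem 4.2.1 is a Lagrangian counterpart of these classes inside the affine surface.

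*Remark 4.2.3 [scope].* Both obstructions use the double-point form $x^2+g(y)$. The arguments here do not decide Q for singularities of multiplicity at least $3$, nor Donaldson's question for smooth hypersurfaces in projective space.
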